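\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{fact}[equation]{Fact}

\newcommand{\lra}{\longrightarrow}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{The geometric dimension of vector bundles over $\R\mathbb P^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The geometric dimension $g$ of every stable vector bundle over every real
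projective space is determined up to an error $O(\log g)$. This solves the
generalized vector field problem asymptotically, including the whole range
below the metastable one.
\end{abstract}

\maketitle

\section{Introduction}

A single numerical function is the subject of this paper.
Let $\xi$ be the Hopf line bundle over $P^n=\R\mathbb P^n$.
Each real vector bundle over $P^n$ is stably equivalent to some multiple
$k\xi$, \cite[Theorem 7.4]{AdamsVF}. Its geometric dimension, $\gd(k,n)$,
is the least rank of a bundle in its stable class. When $k>n$, the maximal
number of everywhere independent sections of $k\xi$ is $k-\gd(k,n)$.

To find $\gd(k,n)$ is the generalized vector field problem,
\cite{ABS}, \cite{LamSec}. The sphere $S^{k-1}$ has $n$ independent vector
fields exactly when $\gd(k,n)=0$, and the immersion problem for $P^n$ is
the case $k=-n-1$.

Lower bounds have come from one cohomology theory after another.
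Stiefel-Whitney classes were followed by $K$-theory, in \cite{Atiyah},
\cite{James}, \cite{AdamsGD} and \cite{DGM}, and then by $BP$ and its
height two quotients, in \cite{Astey} and \cite{Davis}. Further dimensions
were gained with $tmf$, \cite{BDM}, and with the Real Johnson-Wilson theory
$ER(2)$, \cite{KW}, \cite{Banerjee}. This application is one of the reasons
Kitchloo, Lorman and Wilson give for making $ER(2)$ computable, \cite{KLW}.
It raises the question of how much is left for new theories to find.

To answer that, one has to construct sections. In the metastable range,
where the rank is above $n/2$, their existence is a problem in stable
homotopy theory, equivalent to the existence of an axial map,
\cite{HH}, \cite{Crabb}. Below that range the equivalence fails,
\cite{GL}, and one meets the unstable homotopy groups of Stiefel manifolds.
The most complete results we know there, \cite{DGM} and \cite{BeDM},
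concern bundles of a fixed order $2^e$ in $\widetilde{KO}(P^n)$. For large
$n$ their geometric dimension is close to $2e$.

We treat all $k$ and $n$. Logarithms are to the base 2.

\begin{thm}
\label{main}
Let $2^r$ be the least power of $2$ greater than $n$. Let $j$ be the
residue of $k$ modulo $2^r$, with $0\le j<2^r$, and let $2^\nu$ be the exact
power of $2$ dividing $k-j$, with $\nu=\infty$ if $k=j$. Put
\[
G=\left\{
\begin{array}{lcl}
\max\{0,\ n-2\nu\} & \hspace{.3in} & j=0,\\[2pt]
\max\{j,\ n/2-\nu,\ n-6\nu\} && 0<j\le n,\\[2pt]
n && j>n.
\end{array}\right.
\]
There is an absolute constant $C$ such that, for all $k\in\Z$ and $n\ge1$,
\[
|\gd(k,n)-G|\le C\log(G+2).
\]
\end{thm}

The lower bounds here are classical. The term $j$ comes from ordinary
cohomology, the terms $n-2\nu$ and $n/2-\nu$ from $K$-theory, and the term
$n-6\nu$ from $E(2)$. What is new is that sections exist as soon as these
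bounds are exceeded by a logarithm. So no other obstruction, stable or
unstable, can improve on them by more than that.

The difference between the first two lines is real. Adding a single line
bundle can cut the geometric dimension in half.

\begin{cor}
\label{half}
Let $\delta\in\widetilde{KO}(P^n)$ have order $2^e$, with $2\le e\le 2n/5$.
Then, uniformly in $n$,
\[
\gd(\delta)=2e+O(\log e)
\qquad\text{and}\qquad
\gd(\delta+\xi)=e+O(\log e).
\]
\end{cor}

\begin{remark}
The logarithm cannot be dropped from Theorem \ref{main}; see Remark
\ref{logsharp}. For the normal bundle of $P^n$ we have $G=n-O(\log n)$, so
the immersion problem itself lies inside our error term, and we claim
nothing new about it.
\end{remark}

Our main tool is a desuspension theorem, Theorem \ref{desusp}. Roughly, it
says that each step of Adams filtration extends the metastable range by two
dimensions. A section of a Stiefel bundle with $(m-1)$-connected fibre
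which exists modulo filtration $s$, and which can be completed stably, can
be completed unstably if $n$ is a little less than $2m+2s$. We produce such
partial sections with $s$ close to $\nu$, and we complete them stably with a
vanishing line of slope $1/6$.

Several ideas are borrowed. Adams resolutions of Stiefel bundles go back to
the modified Postnikov towers of \cite{GM}. Gaining Adams filtration from
the connective covers of $BO$, and playing it against a vanishing line, is
the strategy of \cite{Stolz} and \cite{BHS}. The use of periodicity maps of
stunted projective spaces comes from \cite{LamKO} and \cite{DGM}. Our
comparison of stable and unstable $\Ext$ is in the spirit of
\cite{BousVan} and \cite{Mahowald}.

Section \ref{prelim} sets up the two resolutions we compare and lists the
results we quote. Section \ref{statements} gives sharper forms of Theorem
\ref{main} and states the three steps of the construction. The lower bounds
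are in Section \ref{lower}, and the three steps occupy Sections
\ref{covers}, \ref{euler} and \ref{unstable}. Everything is assembled in
Section \ref{assembly}. The appendix, Section \ref{appendix}, tabulates $G$.

\section{Preliminaries}
\label{prelim}

Cohomology has coefficients in $\F$ unless we say otherwise. We write $\cA$
for the Steenrod algebra, $\cU$ for the category of unstable $\cA$-modules,
and $U(M)$ for the free unstable algebra on $M\in\cU$. Let $H$ be the mod 2
Eilenberg-MacLane spectrum and $I$ the fibre of the unit $S\to H$. The smash
powers $I^s$ form the Adams tower. Stable homotopy groups are localized at 2.

Let $\phi(n)$ count the integers $0<q\le n$ congruent to $0,1,2$ or $4$
modulo 8. Then $\widetilde{KO}(P^n)$ is cyclic of order $2^{\phi(n)}$ on
$\xi-1$, and $(n-1)/2\le\phi(n)\le n/2+1$. We put $P^n_a=P^n/P^{a-1}$. We use
freely that $\gd(k,n)\le n$, that $\gd(k,n)$ is nondecreasing in $n$, and that
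$\gd(k+1,n)\le\gd(k,n)+1$.

Let $\zeta$ be a vector bundle of rank $N$ over a finite complex $B$, and let
$2\le m<N$. Let $V=V_m(\zeta)$ be the bundle of orthonormal $(N-m)$-frames in
$\zeta$. Its fibres $V_b$ are $(m-1)$-connected, and a section shows that
$\zeta$ has geometric dimension at most $m$.

There is a stable counterpart. Write $\Gamma$ for spaces or spectra of
sections, and $\lambda$ for the Hopf bundle over $P^{N-m-1}$. Define spectra
\[
T_b=\Gamma(P^{N-m-1};S^{\zeta_b\otimes\lambda}),
\qquad
X_m=\Gamma(B;T)=\Gamma(B\times P^{N-m-1};S^{\zeta\otimes\lambda}).
\]
The zero section gives maps $S\to T_b$, and so the stable cohomotopy Euler
class $\theta\in\pi_0X_m$. A frame in $\zeta_b$ gives a nowhere zero section
of $\zeta_b\otimes\lambda=\mathrm{Hom}(\lambda,\zeta_b)$, and scaling it to
infinity is a null-homotopy of $S\to T_b$. So this map extends to
\[
\sigma\colon SV_b\lra T_b,
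\]
where $SV_b$ is the cofibre of $\Sigma^\infty (V_b)_+\to S$.

For a space $Y$, let $RY$ be the space of affine $\F$-linear combinations of
its points, as in \cite[Chapter I]{BK}. We apply $R$ to bundles fibrewise.

\begin{lemma}
\label{stiefel}
Let $M=H^*(\Sigma^{-1}T_b)$.
\begin{enumerate}
\item $M$ is a finite unstable module in degrees $\ge m$, and $\sigma$
induces an isomorphism $U(M)\cong H^*(V_b)$.
\item If $w_i(\zeta)=0$ for $i>m$, then the bundles $R^qV$, $q\ge1$, are
fibre homotopy trivial.
\item If $N$ and $m$ are odd, then $V$, $T$ and $\sigma$ can be trivialized
together over any circle in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The relative cohomology $H^*(BO(N),BO(m))$ is the ideal
$(w_{m+1},\dots,w_N)$. Restricting $w_{i+1}$ to a fibre gives
$x_i\in H^i(V_b)$, and $x_m,\dots,x_{N-1}$ is a simple system of generators,
\cite{Borel}. The relative mod 2 Euler class of $\zeta\otimes\lambda$ in the
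universal example is $\sum_{i>m}w_i\,w_1(\lambda)^{N-i}$, because this is true
of its image in absolute cohomology. Therefore $\sigma^*$ maps $M$
isomorphically onto the span of the $x_i$. This gives (1).

In (2), the $x_i$ extend over the total space $V$. Their products give a map
from $V$ to a product $K$ of mod 2 Eilenberg-MacLane spaces, whose affine
extension $RV\to K$ is an equivalence on each fibre. So $RV$ is trivial, and
then so is $R^qV$.

For (3), the fibres and the map $\sigma$ are acted on by the group
$(O(N)\times O(N-m))/\{\pm1\}$. As $N$ is odd and $N-m$ is even, the image of
$O(N)$ lies in its identity component.
\end{proof}

We compare two cosimplicial spaces. The first is
\[
\Phi^q=\Gamma(B;R^{q+1}V).
\]
Its totalization is the space of sections of the fibrewise 2-completion of
$V$. The second, $\Psi^q$, is the space of null-homotopies of the image of
$\theta$ in $H^{\wedge(q+1)}\wedge X_m$. A point of $\Tot_{s-1}\Psi$ is a lift
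of $\theta$ to $I^s\wedge X_m$.

The inclusion $RY\subset\Omega^\infty(H\wedge Y_+)$ gives the usual
cosimplicial stabilization map
$R^{q+1}Y\to\Omega^\infty(H^{\wedge(q+1)}\wedge Y_+)$. It lands in the fibre
over the unit of $H^{\wedge(q+1)}$, and that fibre is the space of
null-homotopies of $S\to H^{\wedge(q+1)}\wedge SY$. Composing with $\sigma$
gives
\begin{equation}
\label{stab}
f\colon\Phi\lra\Psi.
\end{equation}
All of this is compatible with increasing $m$, by forgetting vectors from a
frame and restricting to a smaller $P^{N-m-1}$.

\begin{defn}
An {\bf $s$-section} of $V_m(\zeta)$ is a point of $\Tot_{s-1}\Phi$. Its
{\bf class} is the resulting lift of $\theta$ to $\pi_0(I^s\wedge X_m)$.
\end{defn}

We quote four results. In the first, $BO\langle q\rangle$ is the
$(q-1)$-connected cover of $BO$.

\begin{fact}[\cite{Stong}]
\label{stong}
If $q\equiv0,1,2,4$ modulo 8, then
$H^*(K(\pi_qBO,q))\to H^*(BO\langle q\rangle)$ is onto in degrees less than
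$2^{\phi(q)-1}$. Hence $BO\langle q+1\rangle\to BO\langle q\rangle$ is zero on
reduced cohomology in those degrees.
\end{fact}

\begin{fact}[\cite{LamKO}, \cite{DMJ}]
\label{period}
For $a$ odd, $n$ even and $0<a<n$, there is a stable map
$P^{n+8}_{a+8}\to P^n_a$ of Adams filtration 4 which is an isomorphism in
$K$-theory, and so in $KO$-theory.
\end{fact}

\begin{fact}[\cite{AdamsPer}, \cite{AD}, \cite{MW}]
\label{lines}
Let $M$ be an $\cA$-module of finite type in degrees $\ge0$. If $M$ is acyclic
for the Milnor operation $Q_0$, then $\Ext^{s,t}_\cA(M,\F)=0$ for $t-s<2s-3$.
If it is acyclic for $Q_0$, $Q_1$ and $Sq(0,2)$, then these groups vanish for
$t-s<6s-c_0$, with $c_0$ independent of $M$.
\end{fact}

Call a point of $\Tot_q$ {\bf liftable} if it lifts to $\Tot_{q+1}$.

\begin{fact}[\cite{BousObs}]
\label{obs}
Let $\Phi$ be any cosimplicial space, $q\ge2$, and let $b\in\Tot_q\Phi$ be
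liftable. For $t\ge2$ there are cosimplicial abelian groups $\pi_t(\Phi,b)$,
depending only on the image of $b$ in $\Tot_2\Phi$. The following statements
about the normalized cochains of $\pi_{q+1}(\Phi,b)$ hold naturally in $\Phi$.
\begin{enumerate}
\item The $(q+1)$-cochains act simply transitively on the vertical homotopy
classes of lifts of $b$ to $\Tot_{q+1}\Phi$.
\item Each lift has an obstruction $(q+2)$-cocycle, which is zero exactly
when that lift is liftable. Changing the lift by a cochain changes the
obstruction by its coboundary, up to sign.
\item Lifts that differ by a coboundary lie in the same component of
$\Tot_{q+1}\Phi$.
\end{enumerate}
\end{fact}

\section{Statement of results for the Stiefel bundles}
\label{statements}

Theorem \ref{main} is a summary of the next two theorems.

\begin{thm}
\label{lowerthm}
With $r$, $j$ and $\nu$ as in Theorem \ref{main},
\[
\gd(k,n)\ge\left\{
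\begin{array}{lcl}
n-2\nu-2 & \hspace{.3in} & j=0,\\[2pt]
\max\{j,\ (n-1)/2-\nu,\ n-6\nu-4\} && 0<j\le n,\\[2pt]
n-6r-4 && j>n.
\end{array}\right.
\]
\end{thm}

\begin{thm}
\label{upperthm}
There is an absolute constant $C$ with the following property. Let $j\ge0$ and
$0\le\nu\le n/2$ be any integers with $k\equiv j$ modulo $2^\nu$, and put
\[
\mu=\nu-\log(n/2-\nu+2)-C.
\]
Then
\[
\gd(k,n)\le\left\{
\begin{array}{lcl}
n-2\mu & \hspace{.3in} & j=0,\\[2pt]
\max\{j+6,\ n/2-\mu,\ n-6\mu\} && j>0.
\end{array}\right.
\]
\end{thm}

The proof of Theorem \ref{upperthm} has three steps. In all of them $B=P^n$
with $n$ even, and $\zeta$ is the bundle of rank $N$ in the stable class of
$k\xi$, where $N$ is odd and sufficiently large. The first step gives partial
sections.

\begin{thm}
\label{partial}
Let $1\le\nu\le n/2$, $0\le j\le m$ and $k\equiv j$ modulo $2^\nu$. Then
$V_m(\zeta)$ has an $s$-section whenever
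\[
1\le s\le\nu-\log(n/2-\nu+2)-7.
\]
\end{thm}

The second step kills their classes, with only a bounded loss of filtration.

\begin{thm}
\label{eulerthm}
There is an absolute constant $c\ge1$ such that:
\begin{enumerate}
\item If $m$ is odd and $s\ge(n-m)/2+c$, then
$\pi_0(I^{s+c}\wedge X_m)\to\pi_0(I^s\wedge X_m)$ is zero.
\item If $k\equiv1$ and $m\equiv n\equiv2$ modulo $4$, $n\ge6$, and
$s\ge(n-m)/6+c$, then
$\pi_0(I^{s+c}\wedge X_m)\to\pi_0(I^s\wedge X_{m+5})$ is zero.
\end{enumerate}
\end{thm}

The third step is the desuspension theorem.

\begin{thm}
\label{desusp}
Let $m\ge5$ be odd, $s\ge3$, and
\[
n\le 2m+2s-10.
\]
If $V_m(\zeta)$ has an $(s+1)$-section whose class maps to zero in
$\pi_0(I^s\wedge X_m)$, then $V_m(\zeta)$ has a section.
\end{thm}

\section{The lower bounds}
\label{lower}

The results of this section are essentially known. We include proofs in order
to have them in the form we need. Write $\ord$ for the 2-adic valuation. If
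$\ord(K-J)=w$ and $0\le J<i\le2^w$, then $\ord(K-l)=\ord(J-l)$ for all
$0\le l<i$ other than $J$. Hence
\begin{equation}
\label{binom}
\ord\binom Ki=w-\ord\left(i\binom{i-1}J\right)\le w.
\end{equation}

The next lemma is a slightly weak form of the theorem of Astey and Davis,
\cite{Astey}, \cite{Davis}.

\begin{lemma}
\label{astey}
If $0\le t\le a$ and $\ord\binom{h+t}{a-t}\le t$, then
$\gd(2h,2a+1)\ge2a-6t-1$.
\end{lemma}

\begin{proof}
Adding a high power of 2, we may take $h$ large. Put $b=h-a+3t$. If the
conclusion fails, then $2h\xi$ has $2b+2$ independent sections. So
$2h(\xi\otimes\lambda)$ has a nowhere zero section over
$P^{2a+1}\times P^{2b+1}$.

Let $E$ be the Lubin-Tate theory of height 2, the completed 2-periodic form of
$E(2)$. Then $E^*(P^\infty\times P^\infty)$ is even, with degree zero part
$E^0[[x,y]]/([2](x),[2](y))$. The Euler class of our bundle is $(x-y)^h$ up to
a unit. Two Gysin sequences show that it lies in $(x^{a+1},y^{b+1})$.

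Pass to the quotient ring $D$ that classifies Drinfeld level 2 structures. It
is a regular local ring with parameters $x$ and $y$,
\cite[Proposition 4.3]{Drinfeld}. Over $D$ the roots of the 2-series are $0$,
$x$, $y$ and the formal difference of $x$ and $y$. So 2 is a unit times
$xy(x-y)$.

Suppose a homogeneous $g\in\Z[x,y]/(x^{a+1},y^{b+1})$ maps to zero in
$D/(x^{a+1},y^{b+1})$. The associated graded ring of the target is a truncated
polynomial ring of characteristic 2, so $g$ is divisible by 2. Then
$xy(x-y)g/2$ also maps to zero. Starting from $(x-y)^h$ and repeating this, we
find that $2^{t+1}$ divides
\[
(xy)^t(x-y)^{h+t}=\pm\binom{h+t}{a-t}x^ay^b.
\]
This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lowerthm}]
The total Stiefel-Whitney class of $k\xi$ is $(1+w_1(\xi))^j$. So
$\gd(k,n)\ge j$ when $j\le n$, and for these $j$ we may assume $\nu$ is finite.

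{\it The case $j=0$.} This is the obstruction of \cite{James},
\cite{AdamsGD} and \cite{DGM}. We may assume $n\ge2$, so that $4$ divides $k$.
Let $a=\lfloor n/2\rfloor$, and let $\beta$ be a bundle over $P^{2a}$ in the
stable class of $k\xi$, of even rank $2l\le\gd(k,n)+1$. The ring
$K^0(P^{2a}\times P^\infty)$ is topologically generated by $x=1-\xi_\C$ and
$y=1-\lambda_\C$, with relations $x^2=2x$, $y^2=2y$ and $x^{a+1}=0$. The
operation $\psi^3$ is the identity on it. Let $\chi$ be the ring map to
$\Z/(2^{a+1})$ that sends $x$ and $y$ to 2.

The bundle $\beta\otimes\lambda$ is stably the complex bundle
$(k/2)\xi_\C\lambda_\C+(l-k/2)\lambda_\C$. So it has a $K$-theory Euler class
$\epsilon$, and 2-locally
\[
\epsilon=\psi^3\epsilon
=(2+\xi_\C\lambda_\C)^{k/2}(2+\lambda_\C)^{l-k/2}\,\epsilon.
\]
Hence $(3^{k/2}-1)\chi(\epsilon)=0$.

The integral cohomology of $P^{2a}\times P^\infty$ in positive even degrees is
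generated by the two Chern classes, and it injects into mod 2 cohomology. Since
$w(\beta)=1$, the ordinary Euler class of $\beta\otimes\lambda$ is
$c_1(\lambda_\C)^l$. The Atiyah-Hirzebruch filtration then gives
$\epsilon\equiv y^l$ modulo $(x,y)^{l+1}$, so $\chi(\epsilon)$ is an odd
multiple of $2^l$. As $\ord(3^{k/2}-1)=\nu+1$, we get $l+\nu\ge a$. This is the
stated bound.

{\it The case $0<j\le n$.} By \cite{Atiyah}, the class
\begin{equation}
\label{gamma}
\gamma^i(k(\xi-1))=\pm2^{i-1}\binom ki(\xi-1)
\end{equation}
is zero for $i>\gd(k,n)$. Take $i=\gd(k,n)+1$, so that $j<i\le2^\nu$. By
(\ref{binom}) we have $\gd(k,n)+\nu\ge\phi(n)\ge(n-1)/2$.

Now put $a=\lfloor(n-1)/2\rfloor$, $h=\lceil k/2\rceil$ and
$j'=\lceil j/2\rceil$. Whenever Lemma \ref{astey} applies, it gives
\begin{equation}
\label{sixt}
\gd(k,n)\ge\gd(2h,2a+1)-1\ge n-6t-4.
\end{equation}
If $j'+\nu<a-\nu$, it applies with $t=\nu$, by (\ref{binom}) with $K=h+\nu$,
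$J=j'+\nu$ and $w=\nu-1$. Otherwise $n-6\nu-4\le j$, and there is nothing more
to prove.

{\it The case $j>n$.} Let $u=2^r-j$. The total Stiefel-Whitney class is inverse
to $(1+w_1(\xi))^u$, so its degree exceeds $n-u$. This settles the case
$u\le2r+1$, and the case $a<r$ is trivial. In the remaining case
$0\le a-r\le j'+r<2^{r-1}$. By Kummer's theorem on carries,
$\ord\binom{h+r}{a-r}<r$. So (\ref{sixt}) holds with $t=r$.
\end{proof}

\begin{remark}
\label{logsharp}
Take $j=1$ and $\phi(n)-\nu=e=2^u-u$, with $n$ large. By (\ref{binom}), the
class (\ref{gamma}) is non-zero for $i=2^u$. So $\gd(k,n)\ge e+\log e$. For
these bundles Theorem \ref{upperthm} is sharp up to an additive constant.
\end{remark}

\section{The connective covers of $BO$}
\label{covers}

Here we prove Theorem \ref{partial}. By a {\bf chain of length $s$} we mean a
sequence $Y_s\to\dots\to Y_0$ of pointed maps of finite connected complexes,
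each of which is zero on reduced cohomology.

We will get chains from the following observation. If a cellular map $Y\to Y'$
is zero on reduced cohomology in degrees $\le d$, then the map from the
$d$-skeleton of $Y$ to the $(d+1)$-skeleton of $Y'$ is zero on reduced
cohomology in all degrees.

\begin{lemma}
\label{chain}
Let $n$ be even, $1\le\nu\le n/2$ and $e=n/2-\nu$. If
$\delta\in\widetilde{KO}(P^n)$ is divisible by $2^\nu$, then $\delta$ factors as
\[
P^n\lra Y_s\lra\cdots\lra Y_0\lra BO
\]
through a chain of length $s\ge\nu-\log(e+2)-7$.
\end{lemma}

\begin{proof}
Let $a=2\nu-1$. Since $\phi(a-1)\le\nu$, the class $\delta$ comes from $P^n_a$.

Suppose that $n+21\le2a$. The map $P^n_a\to P^{n-8}_{a-8}$ of Fact \ref{period}
factors through skeleta of $I^i\wedge P^{n-8}_{a-8}$, for $i=4,3,2,1$, of
dimensions $n,\dots,n+3$. These spectra are $(a-9)$-connected, so they and the
maps between them desuspend to spaces. We obtain a chain of length 4, and
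$\delta$ comes from $P^{n-8}_{a-8}$ because the map is a $KO$-isomorphism.

Repeat this for as long as possible, perhaps not at all. We reach
$P^{n'}_{a'}$ by a chain of length $(a-a')/2$. Here $n'-a'=2e+1$ and
$2a'\le n'+20$, so $n'\le4e+22$.

The map $P^{n'}_{a'}\to BO$ lifts to $BO\langle a'\rangle$. From there to $BO$
the Whitehead tower has $\phi(a'-1)\ge(a'-1)/2$ non-trivial steps. By Fact
\ref{stong}, all but at most the last $\log n'+2$ of them are zero on reduced
cohomology in degrees $\le2n'$. Take skeleta of dimensions $n',n'+1,\dots$ in
these stages to continue the chain. Its total length is at least
\[
\frac{a-1}2-\log(4e+22)-2\ \ge\ \nu-\log(e+2)-7.\qedhere
\]
\end{proof}

\begin{lemma}
\label{extend}
Let $Y_s\to\dots\to Y_0$ be a chain with $s\ge1$, and let $\zeta'$ be a vector
bundle over $B\times Y_0$. If $V=V_m(\zeta')$ has a section over $B\times *$,
then its pullback to $B\times Y_s$ has an $s$-section.
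\end{lemma}

\begin{proof}
We construct a $q$-section over $B\times Y_q$ extending the given section, by
induction on $q$. Over $B\times Y_1$ the Stiefel-Whitney classes of $\zeta'$ are
pulled back from $B\times*$, so they vanish above degree $m$. By Lemma
\ref{stiefel}, the bundles $R^qV$ with $q\ge1$ are trivial there. In particular
the section extends to a section of $RV$, which starts the induction.

In the Bousfield-Kan resolution, all cosimplicial operators except $d^0$ are
affine. Let $C^q$ be the common kernel of the codegeneracies in the simplicial
vector space $\widetilde{\F}[R^qV]$ of reduced chains. It is a natural direct
summand, split off by the operators $1-d^{i+1}s^i$. The map
$\Tot_q\to\Tot_{q-1}$ is fibrewise a principal fibration with group
$\Omega^qC^q$, \cite[Chapter X]{BK}. So the obstruction to extending our
$q$-section one more step, relative to $B\times*$, lies in
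\[
\pi_{q-1}\Gamma(B\times Y_q,B\times*;C^q).
\]
Since $R^qV$ is a trivial bundle, this group is a summand of a product of groups
$H^i(B\times Y_q,B\times*)$, compatibly with pullback. The map $Y_{q+1}\to Y_q$
kills all of these.
\end{proof}

\begin{proof}[Proof of Theorem \ref{partial}]
Apply Lemma \ref{chain} to $\delta=(k-j)(\xi-1)$. Let $\zeta'$ be the bundle of
rank $N$ over $P^n\times Y_0$ that is stably the sum of $j\xi$ and the class
$Y_0\to BO$. Over $P^n\times*$ it is $j\xi\oplus\R^{N-j}$, so Lemma \ref{extend}
applies. Now pull back along the graph of $P^n\to Y_s$, which takes $\zeta'$ to
$\zeta$.
\end{proof}

\section{The Euler class}
\label{euler}

All spectra in this section are 2-local. The second part of the next lemma is
proved by the method of \cite{HPS}.

\begin{lemma}
\label{vanish}
There is an integer $c\ge1$ such that, for every connective spectrum $Z$ of
finite type, the map $\pi_d(I^{s+c}\wedge Z)\to\pi_d(I^s\wedge Z)$ is zero in
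each of the following cases.
\begin{enumerate}
\item $H^*Z$ is acyclic for $Q_0$, and $s\ge d/2+c$.
\item $H^*Z$ is acyclic for $Q_0$ and $Q_1$, and $s\ge d/6+c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be connective and of finite type, and suppose its Adams $E_2$ term
vanishes in stem $d$ and all filtrations above $s$. For $s'>s$, a class in
$\pi_d(I^{s'}\wedge W)$ gives a $d_1$-cycle, hence a $d_1$-boundary. So its image
in $\pi_d(I^{s'-1}\wedge W)$ lifts to $I^{s'+1}\wedge W$. It follows that the
image of $\pi_d(I^{s+1}\wedge W)$ in $\pi_d(I^s\wedge W)$ has infinite Adams
filtration, and is zero. With Fact \ref{lines}, this proves (1).

Call a finite spectrum $Y$ good if there is a $c$ for which the conclusion of (2)
holds for $Y\wedge Z$, for all $Z$ as in (2). Goodness passes to suspensions,
desuspensions and retracts. Let $Y'\to Y\to Y''$ be a cofibration with $Y'$ and
$Y''$ good, with constants $c'$ and $c''$. A class on
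$I^{s+c'+c''}\wedge Y\wedge Z$ dies in $I^{s+c'}\wedge Y''\wedge Z$. So at that
stage it comes from $I^{s+c'}\wedge Y'\wedge Z$, and it dies in
$I^s\wedge Y\wedge Z$. Thus the good spectra form a thick subcategory.

Let $Y$ be the 8-cell spectrum $DA(1)$, \cite{Mathew}. Its cells are even and its
cohomology is the double of $\cA(1)$, which is acyclic for $Sq(0,2)$. The reduced
coproduct of $Sq(0,2)$ is $Q_1\otimes Q_1$, and $Q_1$ is zero on $H^*Y$. By the
K\"unneth theorem, $H^*(Y\wedge Z)$ is acyclic for $Q_0$, $Q_1$ and $Sq(0,2)$. So
$Y$ is good, by Fact \ref{lines} and the first paragraph. As $Y$ is rationally
non-trivial, the thick subcategory theorem, \cite[Theorem 7]{HS}, shows that the
sphere is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eulerthm}]
By Atiyah duality, $X_m$ is the Thom spectrum over $P^n\times P^{N-m-1}$ of
\[
W=k\,\xi\otimes\lambda+(m-k)\lambda-(n+1)\xi+2.
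\]
Its bottom cell has dimension $-d$, where $d=n-m-1$. Let $X^\infty$ be the Thom
spectrum of $W$ over $P^\infty\times P^\infty$. Since $N$ is large, the cells of
$X^\infty/X_m$ have dimension at least $m+2$. So $X_m\to X^\infty$ is an
isomorphism on every $\pi_0(I^s\wedge-)$. We have $H^*X^\infty=\F[x,y]\,u$, where
$x=w_1(\xi)$, $y=w_1(\lambda)$ and $u$ is the Thom class.

If $m$ is odd, then $w_1(W)\ne0$ and $H^*X^\infty$ is acyclic for $Q_0$. Lemma
\ref{vanish} gives (1).

In (2), the coefficients of the three line bundles in $W$ are all 1 modulo 4. Put
\[
w=x^2+xy+y^2,\qquad \Delta=x^2y+xy^2.
\]
Then $Q_0u=0$, $Sq^2u=wu$ and $Q_1u=\Delta u$. The $Q_0$-homology is spanned by
$u$. The operation $Q_1$ is linear over $\F[x^2,y^2]$, and on the basis
$u,xu,yu,wu$ it is given by
\[
u\mapsto y^2\cdot xu+x^2\cdot yu,\qquad
xu\mapsto x^2\cdot wu,\qquad
yu\mapsto y^2\cdot wu,\qquad
wu\mapsto0.
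\]
This is the Koszul complex on $x^2$ and $y^2$, so the $Q_1$-homology is spanned by
$wu$.

We capture both homology classes with three cells. Let
$\rho=\xi+\lambda+\xi\otimes\lambda$. This bundle comes from the tetrahedral
representation of the alternating group $A_4\supset\Z/2\times\Z/2$. The transfer
splits the Thom spectrum of $\rho-3$ over $BA_4$ off the one over
$P^\infty\times P^\infty$. The cohomology of this summand is
$\F[x,y]^{\Z/3}u$, which is spanned by $u$ and $wu$ in degrees $\le2$. Also
$Sq^1(wu)=\Delta u\ne0$. So a minimal cell structure has a subcomplex
\[
F=S^0\cup e^2\cup e^3
\]
whose cohomology has basis $u$, $wu$, $\Delta u$. Its $Q_0$-homology is spanned by
$u$ and its $Q_1$-homology by $wu$.

Four times any real line bundle is trivial on a 3-dimensional complex. So $W+d$
and $\rho-3$ agree on the 3-skeleton of $P^\infty\times P^\infty$, and we get a map
$\Sigma^{-d}F\to X_m$ that is non-zero on $u$. The composite
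$\Sigma^{-d}F\to X^\infty$ is onto in cohomology, and is an isomorphism on $Q_0$-
and $Q_1$-homology. Therefore Lemma \ref{vanish}(2) applies to the $d$-fold
suspension of its cofibre. If $Z$ is the cofibre of $\Sigma^{-d}F\to X_m$, we
conclude that
\[
\pi_0(I^{s+c}\wedge Z)\lra\pi_0(I^s\wedge Z)
\]
is zero. The bottom cell of $X_{m+5}$ has dimension $5-d$, so
$\Sigma^{-d}F\to X_{m+5}$ is null. Hence $X_m\to X_{m+5}$ factors through $Z$, and
(2) follows.
\end{proof}

\section{The unstable Adams resolution}
\label{unstable}

This section proves Theorem \ref{desusp}. We start with the algebra. For $d\ge2$,
let $L(d)$ be the reduced cohomology of the Moore space $S^{d-1}\cup_2e^d$. For
$M\in\cU$, let $K^s(M,d)$ be the cohomology of the fibre of the forgetful map from
the derived $\mathrm{Hom}$ in $\cU$ to the derived $\mathrm{Hom}$ over $\cA$. It
sits in an exact sequence
\[
K^s(M,d)\lra\Ext^s_\cU(M,L(d))\lra\Ext^s_\cA(M,L(d))\lra K^{s+1}(M,d).
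\]

\begin{lemma}
\label{compare}
If $M$ is finite and concentrated in degrees $\ge m\ge5$, then $K^s(M,d)=0$ for
$d<3s+2m-11$.
\end{lemma}

\begin{proof}
Short exact sequences in $M$ give long exact sequences in $K$. So we may take
$M=\Sigma^q\F$ with $q\ge m$. Write
\[
E(q,s,i)=\Ext^s_\cU(\Sigma^q\F,L(q+s+i)),
\]
so that $i$ is the stem. Suspension on $\cU$ has a left adjoint $\Omega$, which
preserves projectives and has one higher derived functor $\Omega_1$. These take
$\Sigma^{q+1}\F$ to $\Sigma^q\F$ and $\Sigma^{2q+1}\F$. The result is the algebraic
EHP sequence, see \cite{Miller}:
\begin{multline}
\label{ehp}
E(2q+1,s-2,i-q+1)\lra E(q,s,i)\\
\lra E(q+1,s,i)\lra E(2q+1,s-1,i-q).
\end{multline}
The colimit of the $E(q,s,i)$ over $q$ is the stable $\Ext$ group of the Moore
spectrum. By Fact \ref{lines}, it is zero for $i<2s-3$.

We claim that $E(q,s,i)=0$ whenever $q\ge5$ and $i<2s-3$. Use induction on $s$, the
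groups with $s<0$ being zero. Since $i-q+1\le i-4<2(s-2)-3$, the first term of
(\ref{ehp}) is zero, and the same holds for all larger $q$. So $E(q,s,i)$ injects
into the stable group. This proves the claim.

By the claim, both outer terms of (\ref{ehp}) vanish if $i-q+1<2s-7$, and again this
persists for larger $q$. With $d=q+s+i$, the forgetful map on $\Ext^s$ is therefore
an isomorphism when $d<3s+2q-8$. Using this for both $s-1$ and $s$ gives the lemma.
\end{proof}

Now assume the hypotheses of Theorem \ref{desusp}, and let $b\in\Tot_s\Phi$ be the
given $(s+1)$-section. Homotopy groups of $\Phi$ and $\Psi$ are based at $b$ and
$f(b)$, and $\pi^p$ denotes the cohomology of a cosimplicial abelian group.

\begin{lemma}
\label{etwo}
For $t\ge s$, the map (\ref{stab}) is surjective on $\pi^t\pi_t$ and injective on
$\pi^{t+1}\pi_t$.
\end{lemma}

\begin{proof}
We must show that the fibre of the map of cochain complexes $\pi_t\Phi\to\pi_t\Psi$
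has no cohomology in degree $t+1$.

Since $\theta$ lifts to $I\wedge X_m$, the mod 2 Euler class of
$\zeta\otimes\lambda$ is zero. So $w_i(\zeta)=0$ for $i>m$. By Lemma \ref{stiefel},
each $R^{q+1}V$ is a trivial bundle whose fibre is a product of mod 2
Eilenberg-MacLane spaces. Restriction from one skeleton of $P^n$ to a smaller one is
onto in cohomology, so it is onto on $\pi_t\Phi^q$. By the Thom isomorphism, it is
also onto on $\pi_t\Psi^q$. Thus the subspaces
\[
P^0\subset P^2\subset\dots\subset P^n
\]
filter both complexes, and the subquotients are the corresponding complexes for
$P^0$ and for the pairs $(P^{2i},P^{2i-2})$. It is enough to treat these.

By excision, we may replace $(P^{2i},P^{2i-2})$ by $(D,\partial D)$, where $D$ is a
tubular neighborhood of a complementary $P^1$. The quotient $D/\partial D$ is a
Moore space with cohomology $L(2i)$. Over $D\simeq S^1$ we can trivialize $V$, $T$
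and $\sigma$, by Lemma \ref{stiefel}(3). Write $V_0$ for the fibre of $V$. The stages
of its Bousfield-Kan tower are simply connected, \cite[I.6]{BK}. So over $D$ the
partial section $b$ is homotopic to a constant section of $V$. This removes all
twisting. The two complexes become the ones that compute the Adams $E_2$ terms for
pointed maps $D/\partial D\to V_0$ and for stable maps from $D/\partial D$ to the
fibre of $\Sigma^{-1}T$.

Since $H^*V_0=U(M)$, their cohomology groups are
\[
\Ext^*_\cU(M,L(t+2i))\qquad\text{and}\qquad\Ext^*_\cA(M,L(t+2i)),
\]
see \cite{BKss} and \cite[Section 1]{Miller}. The map between them is the forgetful
one. Indeed, let $F_\bullet$ be the cotriple resolution of $M$ by free unstable
modules. On cohomology, $f$ maps the bar resolution of $M$ over $\cA$ to
$H^*(R^{\bullet+1}V_0)$ by way of $F_\bullet$. The first identification above is
induced by $U(F_\bullet)\to H^*(R^{\bullet+1}V_0)$, which is a map of free simplicial
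resolutions of $U(M)$.

So the group in question is $K^{t+1}(M,t+2i)$. We have
\[
t+2i\le t+n\le3t+2m-10<3(t+1)+2m-11,
\]
and it vanishes by Lemma \ref{compare}. For $P^0$ the groups involved are
$\Ext^t_\cA(M,\Sigma^t\F)$ and $\Ext^{t+1}_\cU(M,\Sigma^t\F)$. Both are zero by the
connectivity of $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{desusp}]
Let $b_{s-1}$ be the image of $b$ in $\Tot_{s-1}\Phi$. The point $f(b_{s-1})$ is a
lift of $\theta$ to $I^s\wedge X_m$, and by hypothesis this lift is null. So its
component comes from a 2-local null-homotopy of $\theta$ itself, and hence from a
point $z\in\Tot\Psi$. Write $z_q$ for the image of $z$ in $\Tot_q\Psi$.

We construct liftable points $b_q\in\Tot_q\Phi$, each lifting the one before, with
$f(b_q)$ in the component of $z_q$. We already have $b_{s-1}$. Given $b_q$, choose a
lift $b'$. Moving $z_{q+1}$ along a path gives a liftable lift $z'$ of $f(b_q)$.

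By Fact \ref{obs}, the obstruction cocycle of $b'$ maps, up to sign, to the
coboundary of the difference $f(b')-z'$. The injectivity in Lemma \ref{etwo}, with
$t=q+1$, shows that this cocycle is itself a coboundary. So we can choose $b'$ to be
liftable, and then $f(b')-z'$ is a cocycle. By the surjectivity in Lemma \ref{etwo},
we can change $b'$ by a cocycle so that $f(b')-z'$ is a coboundary. The new $b'$ is
still liftable, and $f(b')$ is in the component of $z_{q+1}$. Take it as $b_{q+1}$.

The $b_q$ define a point of $\Tot\Phi$, which is a section of the fibrewise
2-completion of $V$. It remains to lift this to $V$. The fibre of
$V_0\to(V_0)^\wedge_2$ is simply connected, and its homotopy groups are
$\Z[1/2]$-modules. By Lemma \ref{stiefel}(3), the group $\pi_1P^n=\Z/2$ acts
nilpotently on them, and therefore trivially. As $n$ is even, $P^n$ has no cohomology
in positive degrees with such coefficients. So there are no obstructions.
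\end{proof}

\section{$\gd(k,n)$}
\label{assembly}

\begin{proof}[Proof of Theorem \ref{upperthm}]
If $\mu\le0$, the bounds follow from $\gd(k,n)\le n$. Increasing $n$ by a bounded
amount only affects $C$, so we may assume that $n\equiv2$ modulo 4 and $n\ge6$. Let
$c$ be the constant of Theorem \ref{eulerthm}, and put
\[
s=\lfloor\nu-\log(n/2-\nu+2)\rfloor-7-c.
\]
Then $s\ge\mu+C-8-c$. Taking $C$ large, we may assume $s\ge3$, and so $\nu\ge2$. By
Theorem \ref{partial}, $V_m(\zeta)$ has an $(s+c)$-section for each
$m\ge\max\{j,2\}$.

Suppose $j=0$. Let $m$ be the least odd integer with
\[
m\ge\max\{5,\ n-2(s-c),\ n/2-s+5\}.
\]
Theorems \ref{eulerthm}(1) and \ref{desusp} give $\gd(k,n)\le m$. Since $s\le n/2$,
we have $m\le n-2s+2c+6$. For large $C$ this is at most $n-2\mu$.

Suppose $j>0$. Write $j=j_0+i$ with $j_0\equiv1$ modulo 4 and $0\le i\le3$. Then
$j_0\ge1$, and this is the one place where $j>0$ is used. Put $k_0=k-i$, and let $m$
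be the least integer congruent to 2 modulo 4 with
\[
m\ge\max\{j_0,\ n/2-s,\ n-6(s-c)\}.
\]
Take $\zeta$ in the stable class of $k_0\xi$. An $(s+c)$-section of $V_m(\zeta)$
gives one of $V_{m+5}(\zeta)$. By Theorem \ref{eulerthm}(2), its class maps to zero
in $\pi_0(I^s\wedge X_{m+5})$. The integer $m+5$ is odd and $n\le2(m+5)+2s-10$, so
$V_{m+5}(\zeta)$ has a section by Theorem \ref{desusp}. Therefore
\[
\gd(k,n)\le m+5+i\le\max\{j+6,\ n/2-s+11,\ n-6(s-c)+11\}.
\]
For large $C$ this gives the stated bound.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{main} and Corollary \ref{half}]
Theorem \ref{lowerthm} gives the lower bound, and for $j>n$ the upper bound is
$\gd(k,n)\le n$. Let $j\le n$. If $\nu\le n/2$, then $n/2-\nu\le G$, and Theorem
\ref{upperthm} gives the upper bound. If $\nu>n/2$, then $G=j$. In that case Theorem
\ref{upperthm}, with $\lfloor n/2\rfloor$ in place of $\nu$, gives
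$\gd(k,n)\le j+O(1)$.

In the corollary, $\delta=k(\xi-1)$ with $\ord(k)=\phi(n)-e\ge n/10-1/2$. Finitely
many $n$ can be absorbed into the constants, so assume $2^{\ord(k)}>n$. Then $k$ has
$j=0$ and $k+1$ has $j=1$, both with $\nu=\phi(n)-e$. The two values of $G$ are
$2e+O(1)$ and $e+O(1)$.
\end{proof}

\begin{remark}
The proof shows how far the stable theory can be trusted. For $j=1$, the stable bound
$n-6\nu$ stays correct past the end of the metastable range, down to rank $2n/5$.
After that it fails badly. Take $n\equiv2$ modulo 4 and $\nu=n/6+\log n+O(1)$, with a
suitable constant. Theorems \ref{partial} and \ref{eulerthm}, with $m=2$, show that the
Euler class is already zero in $\pi_0X_7$. The geometric dimension, however, is
$n/3+O(\log n)$.
\end{remark}

\section{Appendix}
\label{appendix}

For reference, here are the values of $G$, to within 1, when $2^\nu>n$ and $k-j$ is an
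odd multiple of $2^\nu$. The last column names the theory that gives the lower bound
for $j=1$. For $1<j\le n$, take the larger of $j$ and the entry for $j=1$.

\[
\begin{array}{l|l|l|l}
 & j=0 & j=1 & \\ \hline
\nu\le n/12 & n-2\nu & n-6\nu & E(2),\ \text{metastable}\\
n/12\le\nu\le n/10 & n-2\nu & n-6\nu & E(2),\ \text{unstable}\\
n/10\le\nu\le n/2 & n-2\nu & n/2-\nu & KO,\ \text{unstable}\\
n/2\le\nu & 0 & 1 & H
\end{array}
\]

\end{document}
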